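\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Optimal Steklov domains]{Existence and analyticity of optimal domains for Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq1$. We prove that the $k$-th Steklov eigenvalue has a maximizer among bounded Lipschitz open sets of given area in $\bR^2$ and in $\bH^2$. Every maximizer is a simply connected domain with real-analytic boundary and satisfies
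\[
\sigma_{k-1}<\sigma_k=\sigma_{k+1}.
\]
More generally, every nondecreasing upper semicontinuous function of finitely many eigenvalues has an analytic, simply connected maximizer. With the diameter prescribed instead, the maximum of $\sigma_k$ is attained by a simply connected Lipschitz domain, so the best constant in the planar isodiametric inequality is attained. The main tool is a domain monotonicity principle valid in all dimensions. It also shows that the relaxed maximizers of Bogosel, Bucur and Giacomini in $\bR^n$ are open sets.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

Isoperimetric problems for Steklov eigenvalues go back to Weinstock \cite{Wei54}. Much of the later work concerns upper bounds in terms of volume, perimeter or diameter; see \cite{GP17,CGGS24}. Each such bound raises two questions: does an optimal domain exist, and is it smooth? We answer both, for every eigenvalue, when the area is prescribed in the Euclidean or hyperbolic plane.

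Let $\bM^n$, $n\geq2$, be the space $\bR^n$ or $\bH^n$. Its curvature is $-\kappa$, where $\kappa\in\{0,1\}$. For a bounded open set $\Omega\subset\bM^n$ with Lipschitz boundary and outer normal $\nu$, the problem
\[
\begin{cases}\Delta u=0&\text{in }\Omega,\\ \partial_\nu u=\sigma u&\text{on }\partial\Omega\end{cases}
\]
has eigenvalues $0=\sigma_0(\Omega)\leq\sigma_1(\Omega)\leq\cdots\to\infty$. We write $|\Omega|$, $P(\Omega)$ and $D(\Omega)$ for volume, perimeter and diameter. A \emph{domain} is connected. The class of all nonempty bounded Lipschitz open subsets of $\bM^2$, connected or not, is denoted by $\cL$.

The following isodiametric inequality is due to Bogosel, Bucur and Giacomini in $\bR^n$. Gu and Wan found its optimal growth in $k$ there and proved it in $\bH^n$.

\begin{thm}[{\cite[Proposition 4.3]{BBG17}, \cite[Theorems 1.2 and 1.6]{GW26}}]\label{thm-isodiam}
Every bounded Lipschitz domain $\Omega\subset\bM^n$ satisfies $D(\Omega)\sigma_k(\Omega)\leq C(n,k)$.
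\end{thm}

The inequality was introduced in order to construct optimal shapes. For $k=1$ the Euclidean ball is optimal at fixed volume \cite{Bro01}. For higher eigenvalues, existence is known after the eigenvalue problem is relaxed to rough sets.

\begin{thm}[\cite{BBG17}]\label{thm-BBG}
The relaxed eigenvalue $\sigma_k$ has a bounded maximizer among sets of finite perimeter and given volume in $\bR^n$. In $\bR^2$, a relaxed problem for open sets is solved by a union of at most $k$ disjoint Jordan domains of finite perimeter.
\end{thm}

Such sets could be disconnected, or have corners or cusps. On a cusp the spectrum need not even be discrete \cite{NT08}. So Theorem \ref{thm-BBG} gives neither a solution of the classical problem nor access to shape derivatives. Computations, on the other hand, consistently produce smooth connected shapes with a gap below $\sigma_k$ \cite{AKO17,BBG17}. They led Akhmetgaliyev, Kao and Osting to the following conjecture.

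\begin{conj}[{\cite[Conjecture 1.1]{AKO17}}]\label{conj-AKO}
Up to similarities, $\sigma_k(\Omega)|\Omega|^{1/2}$ has exactly one maximizer in $\bR^2$. It has $k$-fold symmetry and an axis of symmetry. Its $k$-th eigenvalue has multiplicity $2$ for even $k$ and $3$ for odd $k\geq3$.
\end{conj}

To our knowledge, even the existence of a Lipschitz maximizer was open for every $k\geq2$. Our first main result settles existence, topology and regularity.

\begin{thm}\label{thm-main1}
Let $k\geq1$ and $A>0$. Then $\sigma_k$ attains its maximum on $\{\Omega\in\cL:|\Omega|=A\}$. Every maximizer is a simply connected domain with real-analytic boundary, and it satisfies
\[
\sigma_{k-1}(\Omega)<\sigma_k(\Omega)=\sigma_{k+1}(\Omega).
\]
\end{thm}

The uniqueness, symmetry and exact multiplicity in Conjecture \ref{conj-AKO} are not addressed here. For comparison, the regularity theory of Kriventsov and Lin \cite{KL19} for minimizers of higher Dirichlet eigenvalues allows a singular set.

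Theorem \ref{thm-main1} comes from a statement about all of the first $k$ eigenvalues at once. Throughout the paper, $\tau=(\tau_1,\dots,\tau_k)$ satisfies $0\leq\tau_1\leq\dots\leq\tau_k$ and $\tau_k>0$. Put
\[
\cL_\tau=\{\Omega\in\cL:\sigma_j(\Omega)\geq\tau_j\text{ for }1\leq j\leq k\},
\]
and call a set of largest area in $\cL_\tau$ \emph{$\tau$-extremal}.

\begin{thm}\label{thm-main2}
For every $\tau$ there is a $\tau$-extremal set. Every $\tau$-extremal set $\Omega$ is a simply connected domain with real-analytic boundary of geodesic curvature at least $-\tau_k$. Moreover, there are Steklov eigenfunctions $u_1,\dots,u_N$ of $\Omega$, with eigenvalues among the positive $\tau_j$, such that
\begin{equation}\label{eq-overdet}
u_1^2+\dots+u_N^2=|\nabla w|>0\qquad\text{on }\partial\Omega,
\end{equation}
where $-\Delta w+2\kappa w=1$ in $\Omega$ and $w=0$ on $\partial\Omega$.
\end{thm}

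In $\bR^2$, the function $w$ is the torsion function. As a consequence we can treat general spectral functionals, with no differentiability assumption.

\begin{cor}\label{cor-main}
Let $\Phi:[0,\infty)^k\to[-\infty,\infty)$ be upper semicontinuous and nondecreasing in each variable, and let $A>0$. The maximum of $\Phi(\sigma_1(\Omega),\dots,\sigma_k(\Omega))$ over $\{\Omega\in\cL:|\Omega|=A\}$ is attained by a simply connected domain with real-analytic boundary.
\end{cor}

Al Sayed, Bogosel, Henrot and Nacry \cite{ABHN21} proved that $\sigma_k$ has a maximizer among \emph{convex} domains of given diameter. They left existence open without convexity, even for simply connected planar domains \cite[Section 2.1]{ABHN21}. We resolve the planar problem.

\begin{thm}\label{thm-main3}
Let $k\geq1$ and $D>0$. Among bounded Lipschitz domains of diameter $D$ in $\bM^2$, the eigenvalue $\sigma_k$ attains its maximum at a simply connected domain. In particular, the best constant in Theorem \ref{thm-isodiam} is attained in $\bR^2$.
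\end{thm}

Steklov eigenvalues are not monotone under inclusion. The key observation of this paper is that they are monotone under one particular enlargement. If $F$ minimizes $P(F)+\sigma|F|$ among sets containing $E$, then
\[
\sigma_j(F)\geq\min\{\sigma,\sigma_j(E)\}\qquad\text{for all }j.
\]
This holds in every dimension, and it gives regularity information on the sets of Theorem \ref{thm-BBG}.

\begin{thm}\label{thm-main4}
Let $E\subset\bR^n$ maximize the relaxed eigenvalue $\sigma_k$, defined in \eqref{eq-relaxed}, among bounded sets of finite perimeter and the same volume. Put $\sigma=\sigma_k(E)$. Then
\[
P(E)\leq P(F)+\sigma|F\setminus E|
\]
for every bounded $F\supset E$. Up to a null set, $E$ is an open set $\Omega$ with $|B_r(x)\setminus\Omega|\geq4^{-n}|B_r(x)|$ for all $x\notin\Omega$ and $0<r\leq1/\sigma$.
\end{thm}

We do not prove smoothness for $n\geq3$, nor for the maximizers in Theorem \ref{thm-main3}.

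Several ingredients have precedents. One-sided minimality of the perimeter was used by De Philippis and Velichkov \cite{DV14} for Dirichlet eigenvalues under a perimeter constraint. Outward-minimizing sets appear in recent bounds for the first Steklov and Robin eigenvalues \cite{GWZ26,Zha26}. The separation argument that handles multiple eigenvalues comes from the theory of extremal metrics \cite{Nad96,FS16}. The test functions that exclude cusps reflect the essential spectrum found in \cite{NT08}.

Section \ref{sec-2} contains the preliminary facts. Section \ref{sec-3} proves the monotonicity principle and Theorem \ref{thm-main4}. Section \ref{sec-4} proves a compactness theorem in the plane, which yields extremal sets and Theorem \ref{thm-main3}. Section \ref{sec-5} proves analyticity and completes the proofs of the remaining results.

\section{Preliminaries}\label{sec-2}

Integrals are taken with respect to Riemannian volume or boundary measure. We write $d$ for the distance and $B_r(x)$ for geodesic balls. For sets of finite perimeter we follow \cite{Mag12}.

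\subsection{Variational properties}
Let $E\subset\bM^n$ be a bounded set of finite perimeter and positive volume, with reduced boundary $\partial^*E$. For Lipschitz functions $u$ on $\bM^n$ put
\[
Q^\lambda_E(u)=\int_E|\nabla u|^2-\lambda\int_{\partial^*E}u^2,
\]
and define
\begin{equation}\label{eq-relaxed}
\sigma_j(E)=\inf\{\lambda>0:Q_E^\lambda\text{ is negative definite on some space of dimension }j+1\}.
\end{equation}
For Lipschitz open sets this is the usual eigenvalue, by the min-max principle. In general it is the relaxation of \cite{BBG17}, written with a dense class of test functions. Three facts follow at once.
\begin{enumerate}[(V1)]
\item If $c\geq1$ and $Q_F^\lambda\geq Q_E^{c\lambda}$ for all $\lambda\in(0,\sigma]$, then $\sigma_j(F)\geq\min\{\sigma,\sigma_j(E)/c\}$ for all $j$.
\item Filling the bounded components of $\bM^2\setminus\overline\Omega$, for $\Omega\in\cL$, produces a set in $\cL$ and lowers no eigenvalue. Indeed, the set grows and its boundary shrinks.
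\item The eigenvalue $\sigma_k(\Omega)$ is at most the largest of the quotients $\int_\Omega|\nabla u_i|^2/\int_{\partial\Omega}u_i^2$ of any $k+1$ functions with disjoint supports and nonzero traces.
\end{enumerate}

\begin{lem}\label{lem-usc}
If the sets $E_m$ lie in a fixed ball and $1_{E_m}\to1_E$ in $L^1$, then $\limsup_m\sigma_j(E_m)\leq\sigma_j(E)$.
\end{lem}
\begin{proof}
Let $Q_E^\lambda$ be negative definite on a space $S$ of dimension $j+1$. If $u_m\to u$ in $S$, lower semicontinuity of the weighted perimeter gives $\limsup Q_{E_m}^\lambda(u_m)\leq Q_E^\lambda(u)$. The unit sphere of $S$ is compact, so $Q_{E_m}^\lambda$ is negative definite on $S$ for large $m$.
\end{proof}

\subsection{Scaling properties}
We represent $\bM^2$ as $\mathbb C$ or the unit disc $\bD$, with metric $g=e^{2\varphi}|dz|^2$. Here $\varphi=0$ or $\varphi=\log\frac{2}{1-|z|^2}$, respectively. For $0<t\leq1$, the map $z\mapsto tz$ preserves Dirichlet integrals and multiplies the length element by at most $t$. Hence
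\begin{equation}\label{eq-scaling}
\sigma_j(t\Omega)\geq t^{-1}\sigma_j(\Omega).
\end{equation}
The area and diameter of $t\Omega$ are continuous in $t$ and tend to $0$ with $t$. In particular, $\cL_\tau$ contains all small discs.

\subsection{Lipschitz sets}
We use three standard facts about $\Omega\in\cL$. The smooth positive weight $e^\varphi$ on the boundary does not affect them.
\begin{enumerate}[(L1)]
\item There are smooth open sets, with the same number of components as $\Omega$, whose closures, areas and eigenvalues converge to those of $\Omega$. One takes uniformly Lipschitz approximations with converging perimeters and applies \cite[Theorem 3.5]{Bog17}; see also \cite{BGT20}. Compact sets always converge in the Hausdorff sense.
\item A harmonic function in $H^1(\Omega)$ with normal derivative in $L^2(\partial\Omega)$ has trace in $W^{1,2}(\partial\Omega)$ \cite{JK81}. This applies to Steklov eigenfunctions.
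\item Suppose $\Omega$ is a Jordan domain and $f:\bD\to\Omega$ is conformal. Then $f$ is H\"older continuous on $\overline\bD$, $f'$ lies in the Hardy space $H^p(\bD)$ for some $p>1$, and $\log|f'|$ is the Poisson integral of its boundary values \cite{JK82}, \cite[Chapter 7]{Pom92}.
\end{enumerate}

\section{Monotonicity under taking hulls}\label{sec-3}

\subsection{The hull inequality}
Let $E\subset\bM^n$ be a bounded set of finite perimeter and positive volume, and let $\sigma>0$. A \emph{$\sigma$-hull} of $E$ is a minimizer of
\[
J(F)=P(F)+\sigma|F|
\]
among bounded sets $F\supset E$. Intersecting with a geodesic ball does not increase perimeter, so a $\sigma$-hull exists by the direct method.

\begin{thm}\label{thm-hull}
If $F$ is a $\sigma$-hull of $E$, then $Q_F^\lambda\geq Q_E^\lambda$ for all $\lambda\in(0,\sigma]$. Consequently, $\sigma_j(F)\geq\min\{\sigma,\sigma_j(E)\}$ for all $j$.
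\end{thm}
\begin{proof}
Put $G=F\setminus E$. For a Lipschitz function $0\leq\psi\leq1$, let $\chi=(1-\psi)1_F+\psi1_E$. Each set $\{\chi>t\}$ with $0<t<1$ lies between $E$ and $F$. The coarea formula therefore gives
\[
J(F)\leq\int_0^1J(\{\chi>t\})\,dt=\int|D\chi|+\sigma|F|-\sigma\int_G\psi.
\]
Since $D\chi=(1-\psi)D1_F+\psi D1_E-1_G\nabla\psi$, we obtain
\begin{equation}\label{eq-hull}
\int_{\partial^*F}\psi\leq\int_{\partial^*E}\psi+\int_G\big(|\nabla\psi|-\sigma\psi\big).
\end{equation}
By homogeneity, \eqref{eq-hull} holds for every locally Lipschitz $\psi\geq0$. Take $\psi=u^2$ and use $2|u||\nabla u|-\sigma u^2\leq\sigma^{-1}|\nabla u|^2$. This yields
\[
Q_F^\lambda(u)-Q_E^\lambda(u)\geq\Big(1-\frac\lambda\sigma\Big)\int_G|\nabla u|^2\geq0.
\]
The eigenvalue inequality follows from (V1).
\end{proof}

\subsection{Maximizers in all dimensions}
\begin{proof}[Proof of Theorem \ref{thm-main4}]
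Comparison with a ball shows that $\sigma>0$. Let $F$ be a $\sigma$-hull of $E$, so that $\sigma_k(F)\geq\sigma$. If $|F|>|E|$, shrinking $F$ to the volume of $E$ gives an eigenvalue larger than $\sigma$, which is impossible. So $E$ is its own $\sigma$-hull, and this is the first assertion.

The density estimate is now standard; compare \cite{DV14}. Put $m(r)=|B_r(x)\setminus E|$. Comparison with $E\cup B_r(x)$ gives $P(E;B_r(x))\leq m'+\sigma m$ for almost every $r$. With $b=|B_1|^{1/n}$ and $r\leq1/\sigma$, the isoperimetric inequality gives
\[
nb\,m^{\frac{n-1}n}\leq P(B_r(x)\setminus E)\leq2m'+\sigma m\leq2m'+b\,m^{\frac{n-1}n}.
\]
If $m(r)>0$ for all $r>0$, integration yields $m(r)^{1/n}\geq br/4$. Let $\Omega$ be the open set of points $x$ with $m(r)=0$ for some $r>0$. Then $|\Omega\setminus E|=0$. No point outside $\Omega$ is a density point of $E$, so $|E\setminus\Omega|=0$ as well.
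\end{proof}

\subsection{Hulls in the plane}
From now on $n=2$.

\begin{lem}\label{lem-planehull}
Let $\Omega^1,\dots,\Omega^N\subset\bM^2$ be pairwise disjoint smooth bounded domains whose union $E$ has connected closure. Every $\sigma$-hull of $E$ is, up to a null set, a $C^{1,1}$ domain $F\supset E$, and
\[
\sigma_j(F)\geq\min\{\sigma,\sigma_j(\Omega^1\sqcup\dots\sqcup\Omega^N)\}\qquad\text{for all }j.
\]
Here the spectrum of the disjoint union is the union of the spectra.
\end{lem}
\begin{proof}
Extend the outer normal of $\Omega^l$ to a smooth field $Z$ with $|Z|\leq1$ and $|\operatorname{div}Z|\leq\Lambda$. For any bounded set $Y$ of finite perimeter, submodularity and the divergence theorem give
\[
P(Y\cup\Omega^l)-P(Y)\leq P(\Omega^l)-P(Y\cap\Omega^l)\leq\Lambda|\Omega^l\setminus Y|.
\]
Apply this for each $l$ in turn and use $J(F)\leq J(Y\cup E)$. We get
\[
P(F)\leq P(Y)+(\Lambda+\sigma)|Y\triangle F|.
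\]
In dimension two, such an almost minimizer of the perimeter is an open set with $C^{1,\alpha}$ boundary; see \cite{Tam84} and \cite[Part III]{Mag12}. Its weak curvature is bounded by $\Lambda+\sigma$, so the boundary is $C^{1,1}$.

A component of $F$ that misses $E$ could be removed, lowering $J$. So every component meets $E$. The components have disjoint closures and $\overline E$ is connected, so $F$ is connected. Finally, $Q_F^\lambda\geq Q_E^\lambda\geq\sum_lQ_{\Omega^l}^\lambda$ for $\lambda\leq\sigma$, by Theorem \ref{thm-hull}. The min-max principle gives the eigenvalue bound.
\end{proof}

Call a $C^{1,1}$ Jordan domain $\Omega$ \emph{$\sigma$-saturated} if
\begin{equation}\label{eq-saturated}
P(\Omega)\leq P(\Omega\cup G)+\sigma|G|\qquad\text{for every bounded }G\subset\bM^2\setminus\Omega.
\end{equation}
Outward variations show that its geodesic curvature $H$ satisfies $H\geq-\sigma$ almost everywhere. Our sign convention is that $H>0$ for discs.

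\begin{cor}\label{cor-saturate}
Let $\Omega\in\cL$, $k\geq1$ and $\sigma,\epsilon>0$. There is a $\sigma$-saturated domain $\Omega'$ with
\[
|\Omega'|\geq|\Omega|-\epsilon,\qquad\sigma_j(\Omega')\geq\min\{\sigma,\sigma_j(\Omega)\}-\epsilon\quad(1\leq j\leq k).
\]
If $\Omega$ is connected, we can also require that it lie within distance $\epsilon$ of $\Omega'$.
\end{cor}
\begin{proof}
Approximate $\Omega$ by a smooth set, using (L1). If there are several components, move them by isometries, one at a time, from far away until they first touch those already placed. Let $F$ be the domain given by Lemma \ref{lem-planehull}, and fill its holes to obtain $\Omega'$. The estimates follow from that lemma and (V2). For $G$ disjoint from $\Omega'$, minimality of $F$ gives
\[
P(\Omega'\cup G)-P(\Omega')=P(F\cup G)-P(F)\geq-\sigma|G|.\qedhere
\]
\end{proof}

\section{The compactness theorem}\label{sec-4}

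Fix $\tau$, put $\sigma=\tau_k$, and let $K\subset\bM^2$ be a compact set with more than one point. A sequence $(\Omega_m)$ of bounded Lipschitz domains is \emph{admissible} if
\[
\liminf_m\sigma_j(\Omega_m)\geq\tau_j\quad(1\leq j\leq k),\qquad\max_{x\in K}d(x,\Omega_m)\to0.
\]

\begin{thm}\label{thm-compact}
If an admissible sequence exists, then there is a simply connected domain $\Omega\in\cL_\tau$ with $K\subset\overline\Omega$.
\end{thm}

We will choose an admissible sequence of saturated domains with the largest possible limiting area. Maximality of the area will keep the boundaries from touching themselves from outside. The bound on $\sigma_k$ will prevent cusps and necks.

\subsection{Chords and pockets}
Let $\Omega$ be $\sigma$-saturated, with boundary $\Gamma$. A \emph{chord} is a geodesic segment $\gamma$ that meets $\Gamma$ transversally at two distinct endpoints $p,q$ and otherwise lies outside $\overline\Omega$. It cuts from the exterior of $\Omega$ a bounded Jordan domain $G$, the \emph{pocket}. The boundary of $G$ consists of $\gamma$ and an arc $\Gamma_G\subset\Gamma$. Let $\delta$ and $\ell$ be their respective lengths, and let $\alpha,\beta\in(0,\pi)$ be the angles of $G$ at $p$ and $q$. By transversality, the interior $\Omega'$ of $\overline{\Omega\cup G}$ is a Lipschitz domain.

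\begin{lem}\label{lem-pocket}
With this notation, the following hold.
\begin{enumerate}[(a)]
\item $\ell\leq\delta+\sigma|G|$.
\item If $\ell\leq1/\sigma$, then $\alpha\leq\frac32\sigma\delta$.
\item If $\delta\leq1$ and $8\sigma\sqrt\delta\leq1$, then $\sigma_j(\Omega')\geq\min\{\sigma,\sigma_j(\Omega)/(1+\sqrt\delta)\}$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is \eqref{eq-saturated}.

For (b), the isoperimetric inequality gives $|G|\leq(\ell+\delta)^2/4\pi\leq\ell^2/\pi$. Then (a) gives $\ell\leq\delta+\ell/\pi$, so $\ell\leq\frac32\delta$. By the Gauss--Bonnet formula on $G$,
\[
\alpha+\beta=-\int_{\Gamma_G}H-\kappa|G|\leq\sigma\ell\leq\tfrac32\sigma\delta.
\]

For (c), let $0<t<\delta/2$. The circle $\partial B_t(p)$ meets $\gamma$ at exactly one point $x_t$. Follow the circle from $x_t$ into $G$. Near $x_t$ the pocket lies on only one side of $\gamma$, so we leave $G$ before returning to $x_t$. The first exit point $y_t$ lies on $\Gamma_G$. The arc $c_t\subset G$ just traversed has length at most $2\pi\sinh t\leq4\delta$. For Lipschitz $u$, it follows that
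\[
u(x_t)^2\leq(1+\sqrt\delta)\,u(y_t)^2+\Big(1+\frac1{\sqrt\delta}\Big)4\delta\int_{c_t}|\nabla u|^2.
\]
Integrate in $t$, using the coarea inequality for $d(p,\cdot)$ on $\Gamma_G$ and on $G$. Do the same at $q$. The discs $B_{\delta/2}(p)$ and $B_{\delta/2}(q)$ are disjoint, so adding the results gives
\[
\int_\gamma u^2\leq(1+\sqrt\delta)\int_{\Gamma_G}u^2+8\sqrt\delta\int_G|\nabla u|^2.
\]
Hence $Q_{\Omega'}^\lambda\geq Q_\Omega^{(1+\sqrt\delta)\lambda}$ for $\lambda\leq\sigma$, and (V1) applies.
\end{proof}

\subsection{The exterior estimate}
We begin the proof of Theorem \ref{thm-compact}. By Theorem \ref{thm-isodiam}, all admissible sequences eventually lie in one fixed ball. So the supremum $A^*$ of $\limsup|\Omega_m|$ over admissible sequences is finite. A diagonal argument and Corollary \ref{cor-saturate} give an admissible sequence of $\sigma$-saturated domains with $|\Omega_m|\to A^*$. We fix this sequence.

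Write $\Gamma_m=\partial\Omega_m$, with outer normal $\nu_m$. For $q\neq p$, let $\xi(p,q)$ be the unit vector at $p$ that points to $q$.

\begin{lem}\label{lem-exterior}
There is $r_0>0$ such that, for all large $m$,
\begin{equation}\label{eq-exterior}
\la\xi(p,q),\nu_m(p)\ra\leq\tfrac32\sigma\,d(p,q)
\end{equation}
whenever $p\in\Gamma_m$, $q\in\overline{\Omega_m}$ and $0<d(p,q)<r_0$.
\end{lem}
\begin{proof}
We first find $r_0$ such that, for large $m$, every chord of $\Omega_m$ with $\delta<r_0$ has $\ell\leq1/\sigma$. If there is no such $r_0$, a subsequence has chords with $\delta_m\to0$ and $\ell_m>1/\sigma$. By Lemma \ref{lem-pocket}(c), filling their pockets gives another admissible sequence. By Lemma \ref{lem-pocket}(a), its areas have lower limit at least $A^*+\sigma^{-2}$. This contradicts the definition of $A^*$.

Now fix $p\in\Gamma_m$. Sard's theorem applies to the $C^1$ map $y\mapsto\xi(p,y)$ on $\Gamma_m\setminus\{p\}$. So almost every geodesic ray from $p$ meets $\Gamma_m$ only transversally. By density, it suffices to prove \eqref{eq-exterior} for $q\in\Omega_m$ on such a ray. We may assume that the left side is positive.

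The ray then starts outside $\overline{\Omega_m}$. Up to its first return to $\Gamma_m$, it is a chord of length $\delta\leq d(p,q)<r_0$. The left side of \eqref{eq-exterior} equals $\sin\alpha$ for this chord, so Lemma \ref{lem-pocket}(b) finishes the proof.
\end{proof}

\subsection{Exclusion of cusps}
Pass to a subsequence such that $\overline{\Omega_m}\to K'$ and $\Gamma_m\to S$. Then $K'$ is connected and contains $K$ and $S$. For $p\in S$, let $N(p)$ be the set of all subsequential limits of $\nu_m(p_m)$, where $p_m\in\Gamma_m$ and $p_m\to p$. It is a nonempty compact set of unit vectors. By \eqref{eq-exterior},
\begin{equation}\label{eq-limit}
\la\xi(p,q),\nu\ra\leq\tfrac32\sigma\,d(p,q)\qquad\text{for }\nu\in N(p),\ q\in K',\ 0<d(p,q)<r_0.
\end{equation}

\begin{lem}\label{lem-cusp}
For every $p\in S$, the convex hull of $N(p)$ does not contain $0$.
\end{lem}
\begin{proof}
The point $p$ is not isolated in $K'$. Letting $q\to p$ in \eqref{eq-limit} shows that $N(p)$ lies in a closed half-circle. So if the lemma fails, $N(p)$ contains two opposite vectors $\pm\nu$. By \eqref{eq-limit}, for small $r$ the set $K'\cap\partial B_r(p)$ lies in two arcs of total angle $4\arcsin(\frac32\sigma r)$. Choose $r_1<\min\{r_0,D(K')/2\}$ so small that, for $r<r_1$, these arcs do not cover the circle and have total length at most $7\sigma r^2$.

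If $\zeta(r)=r^{-1/2}\eta(\log r)$ with $\eta\in C_c^\infty(\bR)$, then
\[
\int r^2\zeta'^2\,dr=\int\big(\eta'^2+\tfrac14\eta^2\big),\qquad\int\zeta^2\,dr=\int\eta^2.
\]
Taking slowly varying $\eta$, we find nonzero functions $\zeta_0,\dots,\zeta_k\in C_c^\infty(0,r_1)$ with disjoint supports and $\int r^2\zeta_i'^2\leq\frac4{15}\int\zeta_i^2$. Put $v_i=\zeta_i(d(p,\cdot))$. Then
\[
\limsup_m\int_{\Omega_m}|\nabla v_i|^2\leq\int_{K'}|\nabla v_i|^2\leq\frac{28}{15}\sigma\int\zeta_i^2.
\]

Let $m$ be large and let $r$ lie in one of the supports. The circle $\partial B_r(p)$ meets $\Omega_m$, because $\Omega_m$ is connected and has points inside and outside it. The circle also meets the exterior of $\Omega_m$, because its point in direction $\nu$ is not in $K'$. Both statements are uniform in $r$ on the supports. So the circle meets $\Gamma_m$ at least twice, and the coarea inequality gives
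\[
\int_{\Gamma_m}v_i^2\geq2\int\zeta_i^2.
\]
By (V3), $\limsup\sigma_k(\Omega_m)\leq\frac{14}{15}\sigma$. This contradicts admissibility, since $\sigma=\tau_k>0$.
\end{proof}

\subsection{The limit domain}
\begin{proof}[End of the proof of Theorem \ref{thm-compact}]
Fix $p\in S$, and view unit normals as Euclidean unit vectors through the conformal model. By Lemma \ref{lem-cusp} and the definition of $N(p)$, there are a unit vector $e$, a number $c>0$ and a neighborhood $V$ of $p$ such that $\nu_m\cdot e\geq c$ on $\Gamma_m\cap V$ for all large $m$.

Use Cartesian coordinates $(x,y)$ centered at $p$, with $e$ pointing upward. Choose a rectangle $R=(-a,a)\times(-2a/c,2a/c)$ with closure in $V$. In $V$, the curve $\Gamma_m$ is locally a graph of slope at most $1/c$. A vertical segment of $R$ meets it at most once, since every upward crossing leaves $\Omega_m$. Also, $\Gamma_m$ passes through points tending to $p$. Hence, for large $m$,
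\[
\Omega_m\cap R=\{(x,y)\in R:y<\psi_m(x)\},
\]
where $\psi_m$ is $1/c$-Lipschitz on $(-a,a)$. Since $\Gamma_m\to S$, the functions $\psi_m$ converge uniformly to a Lipschitz function whose graph is $S\cap R$.

Put $\Omega=K'\setminus S$. A small ball about a point of $\Omega$ eventually meets $\overline{\Omega_m}$ and misses $\Gamma_m$, so it eventually lies in $\Omega_m$. Thus $\Omega$ is open, and $1_{\Omega_m}\to1_\Omega$ off $S$. The local description shows that $\Omega\in\cL$, $\partial\Omega=S$ and $\overline\Omega=K'$. Since $K'$ is connected, so is $\Omega$. Lemma \ref{lem-usc} gives $\Omega\in\cL_\tau$. If $\Omega$ has holes, we fill them using (V2).
\end{proof}

\subsection{Existence of optimal domains}
\begin{prop}\label{prop-exist}
Let $\Omega_m\in\cL$ satisfy $\liminf\sigma_j(\Omega_m)\geq\tau_j$ for $1\leq j\leq k$. Then some $\Omega\in\cL_\tau$ has $|\Omega|\geq\limsup|\Omega_m|$. In particular, a $\tau$-extremal set exists.
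\end{prop}
\begin{proof}
We may assume that $|\Omega_m|$ tends to a limit in $(0,\infty]$. By Corollary \ref{cor-saturate}, we may also assume that each $\Omega_m$ is connected. The diameters are then bounded, by Theorem \ref{thm-isodiam}. After applying isometries and passing to a subsequence, $\overline{\Omega_m}\to K$ for a compact set $K$, and $|K|\geq\limsup|\Omega_m|$. Theorem \ref{thm-compact} gives the required set. For the last assertion, take a sequence that maximizes the area in $\cL_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main3}]
The supremum $\sigma$ of $\sigma_k$ is positive, and it is finite by Theorem \ref{thm-isodiam}. After applying isometries, the closures of some maximizing sequence converge to a compact set $K$ of diameter $D$. Apply Theorem \ref{thm-compact} with $\tau=(0,\dots,0,\sigma)$. It gives a simply connected Lipschitz domain with $\sigma_k(\Omega)\geq\sigma$ and $D(\Omega)\geq D$. Choose $t\leq1$ with $D(t\Omega)=D$. By \eqref{eq-scaling}, $t\Omega$ is a maximizer.
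\end{proof}

\section{The regularity of extremal sets}\label{sec-5}

Let $\Omega$ be $\tau$-extremal. By (V2), $\bM^2\setminus\overline\Omega$ is connected, so each component of $\Omega$ is a Jordan domain. Connectedness of $\Omega$ will be proved last.

\subsection{Conformal variations}
For a complex polynomial $X$ and small real $t$, the map $T_t(z)=z+tX(z)$ is conformal and injective near $\overline\Omega$. We have
\[
T_t^*g=e^{2th+O(t^2)}g,\qquad h=\operatorname{Re}X'+d\varphi(X).
\]
Let $\cX$ be the real vector space of these functions $h$. The curvature of $T_t^*g$ does not depend on $t$, so
\begin{equation}\label{eq-jacobi}
\Delta h=2\kappa h\qquad\text{for }h\in\cX.
\end{equation}
The choice $X=az^{m+1}$, with $a\in\mathbb C$ and $m\geq0$, gives
\begin{equation}\label{eq-modes}
h=\Big(m+1+\frac{2\kappa|z|^2}{1-\kappa|z|^2}\Big)\operatorname{Re}(az^m).
\end{equation}

\begin{lem}\label{lem-multiplier}
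There are eigenfunctions $u_1,\dots,u_N$ of $\Omega$, with eigenvalues $\lambda_i$ among the positive $\tau_j$, such that $\omega=\sum_iu_i^2$ satisfies
\begin{equation}\label{eq-quadrature}
\int_\Omega h=\int_{\partial\Omega}\omega h\qquad\text{for all }h\in\cX.
\end{equation}
\end{lem}
\begin{proof}
Call $\lambda>0$ \emph{active} if $\lambda=\tau_j=\sigma_j(\Omega)$ for some $j$. On the eigenspace of an active $\lambda$, consider the quadratic form $M_\lambda(h):u\mapsto-\int_{\partial\Omega}hu^2$.

Pulling back by $T_t$ leaves the Dirichlet integral unchanged and multiplies the boundary measure by $e^{th+O(t^2)}$. By Rellich's perturbation theory \cite[Chapter VII]{Kat76}, the eigenvalue branches of $T_t(\Omega)$ through $\lambda$ have as derivatives at $t=0$ the eigenvalues of $\lambda M_\lambda(h)$. The area has derivative $2\int_\Omega h$. If $\int_\Omega h>0$ and every $M_\lambda(h)$ were positive definite, then for small $t>0$ the set $T_t(\Omega)$ would lie in $\cL_\tau$ and have larger area.

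So the image of the linear map $h\mapsto(\int_\Omega h,(M_\lambda(h))_\lambda)$ misses the open convex cone in which all entries are positive. By separation, there are a number $\Lambda\geq0$ and positive semidefinite forms $C_\lambda$, not all zero, with
\[
\Lambda\int_\Omega h+\sum_\lambda\operatorname{tr}\big(C_\lambda M_\lambda(h)\big)=0\qquad\text{for all }h\in\cX.
\]
Diagonalizing each $C_\lambda$ gives eigenfunctions with $\Lambda\int_\Omega h=\int_{\partial\Omega}h\sum_iu_i^2$. By \eqref{eq-modes}, $\cX$ contains a positive function, so $\Lambda=0$ would force every $C_\lambda$ to vanish. We may therefore normalize $\Lambda=1$.
\end{proof}

\subsection{The overdetermined problem}
Let $w\in H_0^1(\Omega)$ solve $-\Delta w+2\kappa w=1$. By the maximum principle, $w$ is positive and bounded, and $2\kappa w\leq1$. In particular, $w$ is superharmonic. The next lemma is the weak form of $-\partial_\nu w=\omega$.

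\begin{lem}\label{lem-weak}
For every $\phi\in H^1(\Omega)$,
\begin{equation}\label{eq-weak}
\int_\Omega\big(\la\nabla w,\nabla\phi\ra+2\kappa w\phi\big)=\int_\Omega\phi-\int_{\partial\Omega}\omega\phi.
\end{equation}
\end{lem}
\begin{proof}
By (L2), $\omega$ is bounded on $\partial\Omega$. Take a disc $B=\{|z|<R\}$ that contains $\overline\Omega$ and is relatively compact in $\bM^2$. Let $\tilde w\in H_0^1(B)$ solve
\[
\int_B\big(\la\nabla\tilde w,\nabla\phi\ra+2\kappa\tilde w\phi\big)=\int_\Omega\phi-\int_{\partial\Omega}\omega\phi\qquad\text{for all }\phi\in H_0^1(B).
\]
This function is smooth near $\partial B$. Green's formula, \eqref{eq-jacobi} and \eqref{eq-quadrature} give $\int_{\partial B}h\,\partial_\nu\tilde w=0$ for every $h\in\cX$. By \eqref{eq-modes}, the restrictions of these $h$ to $\partial B$ include all trigonometric polynomials. Hence $\partial_\nu\tilde w=0$ on $\partial B$.

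Extended by zero, $\tilde w$ thus solves $\Delta\tilde w=2\kappa\tilde w$ on the connected set $\bM^2\setminus\overline\Omega$. It is analytic there and vanishes outside $B$, so it vanishes on the whole set. Since $\Omega$ is Lipschitz, $\tilde w\in H_0^1(\Omega)$, and therefore $\tilde w=w$. Every $\phi\in H^1(\Omega)$ extends to an element of $H_0^1(B)$, which gives \eqref{eq-weak}.
\end{proof}

The boundary condition would degenerate at a common zero of the $u_i$. We show that there is none.

\begin{lem}\label{lem-positive}
The function $\omega$ is positive and H\"older continuous on $\partial\Omega$.
\end{lem}
\begin{proof}
By (L2), each $u_i$ lies in $W^{1,2}(\partial\Omega)\subset C^{1/2}(\partial\Omega)$. Suppose $\omega(p)=0$ for some $p\in\partial\Omega$. The Cauchy--Schwarz inequality along the boundary gives $u_i(z)^2=o(|z-p|)$. Hence
\begin{equation}\label{eq-small}
\int_{\partial\Omega\cap\{|z-p|<3r\}}\omega=o(r^2)\qquad\text{as }r\to0.
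\end{equation}

The exterior cone condition provides $c>0$ with the following property. For each small $r$ there is a point $a$ with $|a-p|=r$ and $|z-a|\geq cr$ for all $z\in\Omega$. Fix an integer $L\geq3$ with $(L-1)c^2\geq5$, and put
\[
\psi=\Big(4-\frac{|z-a|^2}{r^2}\Big)_+,\qquad\phi=\psi^L.
\]
Let $\Delta_0$ denote the Euclidean Laplacian. In $\Omega$,
\[
\Delta_0\phi=\frac{4L}{r^2}\psi^{L-2}\Big((L-1)\frac{|z-a|^2}{r^2}-\psi\Big)\geq\frac{L}{4r^2}\phi.
\]
So $\Delta\phi\geq2\kappa\phi$ in $\Omega$ for small $r$. Integrating by parts in \eqref{eq-weak}, we find
\[
\int_{\partial\Omega}\omega\phi=\int_\Omega\phi+\int_\Omega w(\Delta\phi-2\kappa\phi)\geq\int_\Omega\phi.
\]
We have $\phi\geq1$ on $\{|z-p|<r/2\}$. By the interior cone condition, the right side is at least a positive multiple of $r^2$. But $\phi\leq4^L$, and $\phi$ vanishes for $|z-p|\geq3r$. This contradicts \eqref{eq-small}.
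\end{proof}

\subsection{Analyticity}
\begin{prop}\label{prop-analytic}
The boundary of $\Omega$ is real-analytic, and \eqref{eq-overdet} holds.
\end{prop}
\begin{proof}
Let $f$ map $\bD$ conformally onto a component of $\Omega$. Put
\[
\rho=e^{\varphi\circ f}|f'|,\qquad W=w\circ f,\qquad U_i=u_i\circ f.
\]
Then $W\in H_0^1(\bD)$, each $U_i$ is harmonic, and in the weak sense
\begin{gather}
-\Delta_0W=\rho^2(1-2\kappa W)\qquad\text{in }\bD,\label{eq-W}\\
-\partial_rW=\rho\sum_iU_i^2,\qquad\partial_rU_i=\lambda_i\rho U_i\qquad\text{on }\partial\bD.\label{eq-bc}
\end{gather}
The first boundary condition is \eqref{eq-weak}. By Lemma \ref{lem-positive} and (L3), $\sum_iU_i^2$ is positive and H\"older continuous on $\partial\bD$.

\emph{Step 1: integrability.} Suppose $f'\in H^p(\bD)$ with $1<p<2$. The Hardy--Littlewood embedding $H^p(\bD)\subset L^{2p}(\bD)$ \cite{Dur70} puts the right side of \eqref{eq-W} in $L^p(\bD)$. So $W\in W^{2,p}(\bD)$, and the trace of $\nabla W$ lies in $L^q(\partial\bD)$ with $q=p/(2-p)$. By \eqref{eq-bc}, the boundary values of $f'$ lie in $L^q$, and hence $f'\in H^q(\bD)$.

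Since $1-1/q=2(1-1/p)$, finitely many repetitions starting from (L3) give $f'\in H^p(\bD)$ for some $p>2$. If the value $2$ occurs, we first decrease it slightly. Thus $W\in C^{1,\theta}(\overline\bD)$ for some $\theta\in(0,1)$.

\emph{Step 2: smoothness.} Hopf's lemma gives $-\partial_rW>0$ on $\partial\bD$. So we may write
\begin{equation}\label{eq-boot}
\log|f'|=\log(-\partial_rW)-\log\sum_iU_i^2-\varphi\circ f\qquad\text{on }\partial\bD.
\end{equation}
After decreasing $\theta$, the right side is in $C^\theta$. By (L3) and Privalov's theorem on conjugate functions, $\log f'\in C^\theta(\overline\bD)$.

Suppose now that $\log f'\in C^{m,\theta}(\overline\bD)$. Then $f\in C^{m+1,\theta}$ and $\rho\in C^{m,\theta}$. Schauder theory for \eqref{eq-W} and for the second condition in \eqref{eq-bc} gives $W\in C^{m+2,\theta}$ and $U_i\in C^{m+1,\theta}$. By \eqref{eq-boot}, $\log f'\in C^{m+1,\theta}(\overline\bD)$. By induction, all these functions are smooth on $\overline\bD$, and $f'$ does not vanish there. In particular, \eqref{eq-overdet} holds classically.

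\emph{Step 3: analyticity.} Put $v=\log\rho$. The metric $e^{2v}|dz|^2$ has curvature $-\kappa$. So $(v,W,U_1,\dots,U_N)$ is a smooth solution of
\[
\begin{cases}
\Delta_0v=\kappa e^{2v},\quad\Delta_0W=(2\kappa W-1)e^{2v},\quad\Delta_0U_i=0&\text{in }\bD,\\[2pt]
W=0,\quad\partial_rW+e^v\sum_iU_i^2=0,\quad\partial_rU_i-\lambda_ie^vU_i=0&\text{on }\partial\bD.
\end{cases}
\]
We use Morrey's theorem \cite[Theorem 6.8.2]{Mor66}; see also \cite{KNS78}. It states that a smooth solution of an analytic nonlinear boundary value problem is analytic up to an analytic boundary, provided that the linearization is elliptic in the sense of Douglis and Nirenberg and satisfies the complementing condition.

Give weight $2$ to $v$, and weight $3$ to $W$ and the $U_i$. Give weight $0$ to the equation for $v$, and weight $-1$ to the other interior equations. Give weight $-3$ to the condition $W=0$, and weight $-2$ to the other boundary conditions. The principal part of the linearized system is then the Laplacian acting on each unknown. The principal boundary conditions are
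\[
\dot W=0,\qquad\partial_r\dot W+e^v\Big(\sum_iU_i^2\Big)\dot v=0,\qquad\partial_r\dot U_i-\lambda_ie^vU_i\,\dot v=0.
\]
Freeze the coefficients and consider decaying exponential solutions in a half-plane. The first condition gives $\dot W\equiv0$. The second then gives $\dot v\equiv0$, because $\sum_iU_i^2>0$. The remaining ones give $\dot U_i\equiv0$. So the complementing condition holds, and $v$ is analytic on $\overline\bD$.

The curve $f(\partial\bD)$ has speed $e^v$ and geodesic curvature $e^{-v}(1+\partial_rv)$. Both are analytic, so the Frenet equations show that the curve is analytic.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm-main2}]
In view of Propositions \ref{prop-exist} and \ref{prop-analytic}, only connectedness and the curvature bound remain. Suppose that $\Omega$ has at least two components. Move two of them by isometries until they first touch, and call their union $E$. Their boundaries are distinct analytic Jordan curves, so they meet in a nonempty finite set. Hence $\partial\overline E$ is not an embedded curve.

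By Lemma \ref{lem-planehull}, a $\tau_k$-hull $F$ of $E$ is a $C^{1,1}$ domain, so $|F|>|E|$. The same lemma shows that, for every $\lambda\leq\tau_k$, the domain $F$ has no more eigenvalues below $\lambda$ than the two components together. Place the other components of $\Omega$ far from $F$ and from each other. The resulting set lies in $\cL_\tau$ and has larger area than $\Omega$, a contradiction.

So $\Omega$ is a Jordan domain. Any $\tau_k$-hull of $\Omega$ lies in $\cL_\tau$, and hence equals $\Omega$. Thus $\Omega$ is $\tau_k$-saturated, and $H\geq-\tau_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
By Corollary \ref{cor-saturate} and Theorem \ref{thm-isodiam}, $\sigma_k$ is bounded on the sets of area $A$. So along some maximizing sequence, $(\sigma_1,\dots,\sigma_k)$ converges to a vector $\tau$. By upper semicontinuity, $\Phi(\tau)$ is at least the supremum.

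If $\tau_k=0$, then $\tau=0$ and the disc of area $A$ is a maximizer. Otherwise, let $\Omega$ be $\tau$-extremal. Proposition \ref{prop-exist} gives $|\Omega|\geq A$. Choose $t\leq1$ with $|t\Omega|=A$. By \eqref{eq-scaling} and the monotonicity of $\Phi$, the set $t\Omega$ is a maximizer. By Theorem \ref{thm-main2}, it is a simply connected domain with analytic boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main1}]
Existence is a case of Corollary \ref{cor-main}. Let $\Omega$ be any maximizer, and put $\sigma=\sigma_k(\Omega)>0$ and $\tau=(0,\dots,0,\sigma)$. Then $\Omega$ is $\tau$-extremal. Indeed, by \eqref{eq-scaling}, a larger set in $\cL_\tau$ could be shrunk to a set of area $A$ with $\sigma_k>\sigma$. So Theorem \ref{thm-main2} applies, and every $u_i$ in \eqref{eq-overdet} has eigenvalue $\sigma$.

Suppose that $\sigma_{k-1}(\Omega)=\sigma$. Then $\Omega$ has at most $k-1$ eigenvalues below $\sigma$. A small disc far from $\Omega$ adds exactly one more. The union lies in $\cL_\tau$ and has larger area, which is impossible. Hence $\sigma_{k-1}(\Omega)<\sigma$.

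Finally, an eigenfunction with eigenvalue $\sigma$ has mean zero on the connected curve $\partial\Omega$, so it vanishes somewhere on that curve. By \eqref{eq-overdet}, the $u_i$ have no common zero on $\partial\Omega$. The eigenspace therefore has dimension at least two, and $\sigma_{k+1}(\Omega)=\sigma_k(\Omega)$.
\end{proof}

\end{document}
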